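\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Definition}[equation]{Definition}
\newenvironment{Point}[1]%
  {\refstepcounter{equation}\par\medskip\noindent{\bf\theequation}\ #1\ \itshape}%
  {\par\medskip}

\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\OO{\mathcal O}
\def\C{\mathcal C}
\def\F{\mathcal F}
\def\Par{\mathcal P}
\def\Sym{\mathfrak S}
\def\GL{\operatorname{GL}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\rad{\operatorname{rad}}
\def\ket#1{|#1\rangle}

\title{Gradings and Morita equivalences for the\\ finite general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
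The group algebra of $\GL_n(q)$ in non--defining characteristic $p$ is shown
to be positively graded whenever $p$ is large compared with $n$. The graded
Cartan matrices of its unipotent blocks are computed from the canonical basis
of the Fock space. We also determine, for $p\nmid q-1$, which unipotent blocks
of positive defect are Morita equivalent to blocks of symmetric groups. This
happens exactly when the defect groups are abelian and $q$ is a primitive root
modulo $p^2$.
\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$ and let $q$ be
a prime power which is not divisible by $p$. Let $e$ be the order of $q$ in
$k^\times$. Except in Corollary~\ref{all blocks} we assume that $e\ge2$. Write
$p^a$ for the largest power of $p$ dividing $q^e-1$ and set
$$m=(p^a-1)/e.$$
The {\sf unipotent blocks} $B(\kappa,w)$ of the algebras $k\GL_n(q)$ are indexed
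by an $e$--core $\kappa$ and a {\sf weight} $w\ge0$, where $n=|\kappa|+ew$. The
defect groups of $B(\kappa,w)$ are abelian if and only if $w<p$. Its unipotent
characters $\chi_\lambda$ and its simple modules $D(\mu)$ are both indexed by the
set $\Par(\kappa,w)$ of partitions with $e$--core $\kappa$ and weight $w$.

Dipper and James~\cite{DJ} computed the decomposition numbers of these blocks in
terms of the $q$--Schur algebra. Like the Ariki--Koike algebras, the $q$--Schur
algebra has since turned out to be graded~\cite{BK,Ar,SW}. In characteristic zero
its graded decomposition numbers are the coefficients $d_{\lambda\mu}(v)$ of the
canonical basis of the Fock space~\cite{LT,VV}. However, the $q$--Schur algebra
only describes a quotient of $B(\kappa,w)$. Our main result carries the graded
theory over to the whole block.

Call a grading $A=\bigoplus_iA_i$ {\sf positive} if $A_i=0$ for $i<0$ and $A_0$ is
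semisimple. The conjugate of a partition $\mu$ can be written uniquely as
$\mu'=\mu^{\rm r}+e\mu^{\rm f}$ with $\mu^{\rm r}$ $e$--restricted. For a partition
$\alpha$ let $\mu[\alpha]=(\mu^{\rm r}+e\alpha)'$. Finally, let
$c^\lambda_{\alpha\gamma}$ be a Littlewood--Richardson coefficient and let
$s_\gamma*s_\delta$ be the Kronecker product of two Schur functions.

\begin{Theorem}\label{graded}
Suppose that $w<p$ and that $[\chi_\lambda:D(\mu)]=d_{\lambda\mu}(1)$ for all
$\lambda,\mu\in\Par(\kappa,w)$. Then $B(\kappa,w)$ has a positive grading whose
graded Cartan invariants are
$$c_{\mu\nu}(t)=\sum_{\substack{\alpha,\beta,\gamma,\delta\\ |\gamma|=|\delta|}}
  c^{\mu^{\rm f}}_{\alpha\gamma}\,c^{\nu^{\rm f}}_{\beta\delta}\,
  (s_\gamma*s_\delta)(t^2,t^4,\dots,t^{2m})
  \sum_\lambda d_{\lambda,\mu[\alpha]}(t^m)\,d_{\lambda,\nu[\beta]}(t^m).$$
\end{Theorem}

The terms with $\gamma=\delta=\emptyset$ give the graded Cartan matrix of the
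$q$--Schur algebra. The remaining terms account for the non--unipotent characters
of the block.

The second hypothesis is the conclusion of James' conjecture for $B(\kappa,w)$.
By Williamson~\cite{Wi} it does not follow from the first, but it does hold once
$p$ is large compared with $n$. Together with the Jordan decomposition of
Bonnaf\'e and Rouquier~\cite{BR} this gives a statement about the whole group
algebra.

\begin{Corollary}\label{all blocks}
For each $n$ there is an integer $p_0$ such that $k\GL_n(q)$ has a positive
grading whenever $p\ge p_0$ and $p\nmid q$.
\end{Corollary}

Rouquier~\cite{Ro} showed that gradings can be transported along derived
equivalences. By the theorem of Chuang and Rouquier~\cite{CR}, it was therefore
known that $B(\kappa,w)$ has a non--trivial grading when $0<w<p$. Transport gives
no control over the signs of the degrees, and Rouquier asked whether blocks with
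abelian defect groups can be graded without negative degrees.
Corollary~\ref{all blocks} answers this for the general linear groups in large
characteristic. Positivity also restricts the structure of the projective
modules.

\begin{Corollary}\label{Loewy}
Under the hypotheses of Theorem~\ref{graded}, the Loewy length of $B(\kappa,w)$
is at most $w\max(m,2)+1$.
\end{Corollary}

Next, $m=1$ if and only if $q$ is a primitive root modulo $p^2$. In this case we
can identify the block up to Morita equivalence, with no assumption on its
decomposition numbers.

\begin{Theorem}\label{iff}
Suppose that $w\ge1$. Then $B(\kappa,w)$ is Morita equivalent to a block of a
symmetric group over $k$ if and only if $w<p$ and $q$ is a primitive root modulo
$p^2$.
\end{Theorem}

Up to Morita equivalence, these blocks therefore have the presentation as
cyclotomic quiver Hecke algebras found by Brundan and Kleshchev~\cite{BK}.
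Similarly, the recent proof of the Kleshchev--Martin conjecture (see~\cite{BSW})
shows that their simple modules have no self--extensions.

Some special cases and relatives of these results are known. For Rouquier blocks,
the positive grading and the Morita equivalence both follow from theorems of
Turner~\cite{Tu}, Hida and Miyachi~\cite{Mi}, and Chuang and Kessar~\cite{CK}. For
arbitrary $\kappa$, the results of~\cite{CR} then give a derived equivalence in
place of the Morita equivalence of Theorem~\ref{iff}. James and Mathas~\cite{JM}
proved that adding an empty runner to the abacus preserves the polynomials
$d_{\lambda\mu}(v)$. Chuang and Miyachi~\cite{CM} lifted this to equivalences for
$q$--Schur algebras in characteristic zero. Their method, which is to start from a
Rouquier block and use the uniqueness of perverse equivalences, is the one that we
follow in section~3.

The block in Theorem~\ref{iff} is also obtained by adding a runner. In the
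notation of section~2, the precise statement is the following.

\begin{Theorem}\label{runner}
Suppose that $m=1$, so that $p=e+1$, and that $1\le w<p$. Let $\tau$ be a
$p$--core whose first gaps $y_*<y_0<\dots<y_{e-1}$ satisfy $y_0-y_*>(w-1)p$. Let
$\kappa$ be the $e$--core obtained by deleting the runner of $y_*$. Then
$B(\kappa,w)$ is Morita equivalent to the symmetric group block with $p$--core
$\tau$ and weight $w$.
\end{Theorem}

For example, take $p=3$, $w=2$ and $\tau=(1^2)$. The principal $3$--block of
$\GL_4(q)$ is then Morita equivalent to a block of $\Sym_8$ for all
$q\equiv2,5\pmod 9$. For $q=2$ this reflects the isomorphism
$\GL_4(2)\cong\mathfrak A_8$.

Theorems~\ref{iff} and~\ref{runner} are proved in section~4. In section~5 we prove
Theorem~\ref{graded} by realizing the block as the endomorphism ring of a graded
tilting complex over a wreath product. The graded class of this complex can be
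computed in the $q$--Schur algebra. What the $q$--Schur algebra misses is
expressed by Heisenberg operators on the Fock space, and these commute with the
passage from one block to the next.

Our methods have two limits. They give no grading when $w\ge p$. They also do not
reach the unitary and symplectic groups at unitary primes, where the parameters of
the Hecke algebra are not separated in the sense of Dipper and Mathas~\cite{DM}.
There the decomposition matrices stabilize for large $p$, by work of
Eteve~\cite{Et}, but we do not determine them.

\section{Rouquier blocks}

The {\sf beads} of a partition $\lambda$ are the integers $\lambda_j-j$, for
$j\ge1$, and the other integers are its {\sf gaps}. If $g_1<g_2<\dots$ are the gaps
then $\lambda'_j=j-1-g_j$. In particular, $\lambda$ is $e$--regular if and only if
consecutive gaps differ by at most $e$. The {\sf runners} of the $e$--abacus are
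the residue classes modulo $e$. Adding an $i$--node to $\lambda$ moves a bead from
runner $i-1$ to the next position, which is on runner $i$.

Let $\kappa$ be an $e$--core. Its {\sf first gaps} $x_0<\dots<x_{e-1}$ are the
smallest gaps on the $e$ runners. A partition $\lambda\in\Par(\kappa,w)$ is
determined by its {\sf quotient} $(\lambda^{(0)},\dots,\lambda^{(e-1)})$, where
$\lambda^{(i)}$ is read from the runner of $x_i$. Let $\lambda^\dagger$ be the
multipartition obtained from the quotient by conjugating the components of odd
index. We call $\kappa$ a {\sf Rouquier core} for $w$ if
$$x_i-x_{i-1}\equiv1\pmod e\quad\text{and}\quad x_i-x_{i-1}>(w-1)e
  \qquad\text{for }0<i<e.$$
Throughout, $w\ge1$ and $\rho$ is the $e$--core for which all of these differences
equal $(w-1)e+1$. (Theorem~\ref{graded} is trivial when $w=0$.)

\begin{Lemma}\label{Frobenius part}
Suppose that $\mu\in\Par(\rho,u)$, where $u\le w$. Then
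$\mu^{\rm f}=(\mu^{(0)})'$ and $\mu[\emptyset]$ has quotient
$(\emptyset,\mu^{(1)},\dots,\mu^{(e-1)})$.
\end{Lemma}

\begin{proof}
Let $\nu$ be the partition with core $\rho$ and the stated quotient, and put
$b=|\mu^{(0)}|$. The gaps of $\nu$ which are not on the runner of $x_0$ are at
least $x_1-(w-b)e$, and this exceeds $x_0+(b-1)e$. Hence every gap of $\nu$ exceeds
$x_0-e$. As $x_0,x_0+e,\dots$ are all gaps, $\nu$ is $e$--regular. Moreover, the
first $b$ gaps of $\nu$ are $x_0,\dots,x_0+(b-1)e$. Passing from $\nu$ to $\mu$
lowers the $j$th of these by $e(\mu^{(0)})'_j$ and fixes all other gaps. Therefore
$\mu'=\nu'+e(\mu^{(0)})'$.
\end{proof}

Let $\OO$ be a sufficiently large complete discrete valuation ring of
characteristic zero with residue field $k$. We write $K_0(A)$ for the Grothendieck
group of the finite dimensional $A$--modules. An ordinary character $\chi$ has a
class $[\chi]$ in the Grothendieck group of its block, given by reduction
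modulo~$p$.

\begin{Point}{\cite{FS,DJ}}\label{blocks}
The defect groups of $B(\kappa,w)$ are isomorphic to the Sylow $p$--subgroups of
$C_{p^a}\wr\Sym_w$. The matrix $([\chi_\lambda:D(\mu)])$ is unitriangular for the
dominance order. In particular, the classes $[\chi_\lambda]$, for
$\lambda\in\Par(\kappa,w)$, form a basis of $K_0(B(\kappa,w))$.
\end{Point}

Let $b(\tau,w)$ be the symmetric group block with $p$--core $\tau$ and weight $w$,
and write $\psi_\lambda$ for the irreducible characters of the symmetric groups.
The classes $[\psi_\lambda]$ with $\lambda$ $p$--regular are linearly independent.

The block $B(\emptyset,1)$ has cyclic defect groups. Its Brauer tree is a line with
$e$ edges $D_0,\dots,D_{e-1}$. The exceptional vertex has multiplicity $m$ and is
at the free end of $D_0$. The other vertices are the characters
$\xi_i=\chi_{(i+1,1^{e-1-i})}$, and $[\xi_i]=[D_i]+[D_{i+1}]$, where $D_e=0$.

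The basic algebra $Z_m$ of this block has vertices $0,\dots,e-1$, one arrow in each
direction between consecutive vertices, and a loop $z$ at $0$. The relations are as
follows. Paths from $i$ to $i\pm2$ are zero, as are the products of $z$ with the
other arrows. The two cycles of length two at an inner vertex are equal, and the
cycle $0\to1\to0$ equals $z^m$. We grade $Z_m$ by giving $z$ degree $2$ and the
other arrows degree $m$, and we set $\bar Z=Z_m/(z)$.

When $p=e+1$ the basic algebra of $b(\emptyset,1)$ is $Z_1$. We make this
identification so that the characters $\eta_i=\psi_{(i+1,1^{p-1-i})}$ have classes
$[\eta_0]=[D_0]$ and $[\eta_{i+1}]=[\xi_i]$.

We next recall some facts about wreath products; see~\cite{CT:wreath}. Suppose that
$w<p$ and that $Z$ is a finite dimensional graded algebra with simple modules
$D_0,\dots,D_{e-1}$. Given $Z$--modules $M_0,M_1,\dots$ and a multipartition
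$\sigma$ of $w$, let $M(\sigma)$ be the $Z\wr\Sym_w$--module induced from
$\bigotimes_iM_i^{\otimes|\sigma^{(i)}|}\otimes S^{\sigma^{(i)}}$, where $S^\alpha$
is a Specht module. The same construction applies to characters. The modules
$D(\sigma)$ are the simple $Z\wr\Sym_w$--modules. If $P_i$ is the projective cover
of $D_i$ then $P(\sigma)$ is the projective cover of $D(\sigma)$.

Identify $[D(\sigma)]$ with the symmetric function $\prod_is_{\sigma^{(i)}}[X_i]$ in
$e$ alphabets, and let $t$ be the grading shift. In plethystic notation,
\begin{equation}\label{wreath class}
[M(\sigma)]=\prod_is_{\sigma^{(i)}}\Big[\sum_j[M_i:D_j]_t\,X_j\Big].
\end{equation}
The {\sf Cartan tensor} of $Z$ is $\sum_{i,j}c_{ij}(t)[D_i]\otimes[D_j]$, where
$c_{ij}(t)=\dim_t\Hom(P_i,P_j)$; we use the same term for any graded algebra. Write
the second tensor factor in alphabets $Y_j$. By (\ref{wreath class}) and the Cauchy
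identity, the Cartan tensor of $Z\wr\Sym_w$ is
\begin{equation}\label{wreath Cartan}
h_w\Big[\sum_{i,j}c_{ij}(t)X_iY_j\Big].
\end{equation}

All of our arguments start from the following description of the Rouquier blocks.

\begin{Point}{}\label{Rouquier}
Suppose that $w<p$.
\begin{enumerate}
\item[\rm(i)] {\rm(Turner~\cite{Tu}, Hida--Miyachi~\cite{Mi})} The algebras
$B(\rho,w)$ and $B(\emptyset,1)\wr\Sym_w$ are Morita equivalent over $\OO$, by an
equivalence which sends $\chi_\lambda$ to $\xi(\lambda^\dagger)$.
\item[\rm(ii)] {\rm(Chuang--Kessar~\cite{CK}, Chuang--Tan~\cite{CT:filt})} If
$\tau$ is a Rouquier $p$--core for $w$ then $b(\tau,w)$ and
$b(\emptyset,1)\wr\Sym_w$ are Morita equivalent over $\OO$, by an equivalence which
sends $\psi_\lambda$ to $\eta(\lambda^\dagger)$.
\end{enumerate}
\end{Point}

Tensoring with the sign representation of $\Sym_w$ conjugates every component. So
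in either part we may conjugate the components of even index instead of those of
odd index.

\section{Passing between blocks}

Fix a residue $i$. Interchanging runners $i-1$ and $i$ defines an involution $s_i$
on the set of partitions, which maps $\Par(\kappa,w)$ onto $\Par(s_i\kappa,w)$. Any
two $e$--cores are joined by a sequence of these involutions.

Let $h(\lambda)$ be the number of addable $i$--nodes of $\lambda$ minus the number
of removable $i$--nodes. Assume that $j=h(\kappa)$ is non--zero or, equivalently,
that $s_i\kappa\ne\kappa$. Let $\Sigma$ be the set of partitions which can be
obtained from $\Par(\kappa,w)$ by adding and removing $i$--nodes. The subsets of
$\Sigma$ on which $h=j$ and $h=-j$ are $\Par(\kappa,w)$ and $\Par(s_i\kappa,w)$,
respectively.

\begin{Definition}
A {\sf realization} of $\Sigma$ is an $\mathfrak{sl}_2$--categorification
$\C=\bigoplus_h\C_h$, in the sense of~\cite{CR}, together with linearly independent
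classes $[\lambda]\in K_0(\C_{h(\lambda)})$, for $\lambda\in\Sigma$, on which $E$
and $F$ act by removing and adding an $i$--node in all possible ways. We require
each $\C_h$ to be the module category of a finite dimensional algebra. An
equivalence between weight categories of two realizations is {\sf adapted} if it
sends $[\lambda]$ to $[\lambda]$ for all $\lambda$.
\end{Definition}

By~\cite[\S7.3]{CR}, the unipotent blocks which meet $\Sigma$ give a realization
with $[\lambda]=[\chi_\lambda]$. Here $E$ and $F$ are summands of Harish--Chandra
restriction and induction. The symmetric groups carry analogous
categorifications~\cite[\S7.1]{CR}.

We state the next result for $j>0$. When $j<0$ the roles of $E$ and $F$ are
exchanged. Let $\C_j^r$ and $\C_{-j}^r$ be the Serre subcategories of objects killed
by $E^{r+1}$ and $F^{r+1}$, respectively. Let $D^r_{\pm j}$ be the full subcategory
of $D^b(\C_{\pm j})$ consisting of the complexes with cohomology in $\C^r_{\pm j}$.

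\begin{Point}{(Chuang--Rouquier \cite[Theorem~6.4]{CR}, \cite[\S8]{CR:perverse}; see
also~\cite{HLLY})}\label{Rickard}
There is a complex of functors $\Theta$, with terms $F^{(j+r)}E^{(r)}$ for $r\ge0$,
which induces an equivalence $D^b(\C_j)\to D^b(\C_{-j})$. It restricts to
equivalences $D_j^r\to D^r_{-j}$. The induced equivalence
$D_j^r/D_j^{r-1}\to D^r_{-j}/D^{r-1}_{-j}$ is exact for the standard
$t$--structures, up to a shift which depends only on $r$.
\end{Point}

The following is an instance of the uniqueness of perverse
equivalences~\cite{CR:perverse}; compare~\cite{CM}.

\begin{Proposition}\label{transport}
Let $\C$ and $\tilde\C$ be realizations of $\Sigma$, and suppose that the classes
$[\lambda]$ with $h(\lambda)=j$ span $K_0(\C_j)$. Let
$\Gamma\colon\C_j\to\tilde\C_j$ be an adapted equivalence. Then the derived
equivalence $\Psi=\Theta\Gamma\Theta^{-1}$ restricts to an adapted equivalence
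$\C_{-j}\to\tilde\C_{-j}$.
\end{Proposition}

\begin{proof}
We may assume that $j>0$. Let $M\in\C_j$ and write
$[M]=\sum_\lambda a_\lambda[\lambda]$. Since $E$ is exact, $E^{r+1}M=0$ if and only
if $\sum_\lambda a_\lambda E^{r+1}[\lambda]=0$. By linear independence, this
condition depends only on the integers $a_\lambda$ and not on the realization.
Therefore $\Gamma$ identifies $\C_j^r$ with $\tilde\C_j^r$ for all $r$.

By (\ref{Rickard}), $\Psi$ now preserves the filtrations and is exact on their
subquotients. That is, if $M\in\C_{-j}^r$ then $H^0(\Psi M)\in\tilde\C_{-j}^r$ and
$H^l(\Psi M)\in\tilde\C_{-j}^{r-1}$ for $l\ne0$. The same holds for $\Psi^{-1}$.

We show by induction on $r$ that $\Psi$ restricts to an equivalence
$\C^r_{-j}\to\tilde\C^r_{-j}$, the case $r=-1$ being trivial. Take a non--zero
$M\in\C^r_{-j}$, and let $N=H^l(\Psi M)$ be the highest non--zero cohomology group
of $\Psi M$. There is a non--zero map $\Psi M\to N[-l]$, and hence a non--zero map
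$M\to\Psi^{-1}(N)[-l]$. If $l>0$ then $\Psi^{-1}(N)$ is a module, by induction, and
no such map exists. So $l\le0$. Dually, $\Psi M$ has no cohomology in negative
degrees. Thus $\Psi M\in\tilde\C^r_{-j}$. The same argument applies to $\Psi^{-1}$,
which completes the induction.

Finally, in both realizations $\Theta$ acts on the Grothendieck group as
$\sum_r(-1)^rF^{(j+r)}E^{(r)}$. This operator sends $[\lambda]$ to
$\pm[s_i\lambda]$, with a sign which does not depend on the realization. Hence
$\Psi$ is adapted.
\end{proof}

\section{The Morita equivalence}

Until the proof of Theorem~\ref{iff}, assume that $m=1$ and $1\le w<p$. Say that a
$p$--core $\tau$ is {\sf separated} if its first gaps $y_*<y_0<\dots<y_{e-1}$
satisfy $y_0-y_*>(w-1)p$.

For such a core there is a unique increasing bijection
$\phi\colon\Z\to\Z\setminus(y_*+p\Z)$ for which the preimage of the set of beads of
$\tau$ is the set of beads of a partition $\kappa$. We have $\phi(x+e)=\phi(x)+p$,
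and $\kappa$ is the $e$--core in Theorem~\ref{runner}. Every $e$--core arises in
this way. For any partition $\lambda$, let $\lambda^+$ be the partition whose beads
are $y_*-p,y_*-2p,\dots$ together with the images under $\phi$ of the beads of
$\lambda$. If $\lambda\in\Par(\kappa,w)$ then $\lambda^+$ has $p$--core $\tau$ and
quotient $(\emptyset,\lambda^{(0)},\dots,\lambda^{(e-1)})$.

Call $\tau$ {\sf good} if there is a Morita equivalence from $B(\kappa,w)$ to
$b(\tau,w)$ which sends $[\chi_\lambda]$ to $[\psi_{\lambda^+}]$ for all
$\lambda\in\Par(\kappa,w)$. We shall show that every separated core is good.

\begin{Lemma}\label{base}
Suppose that $\tau$ is a Rouquier $p$--core for $w$ and that $\kappa=\rho$. Then
$\tau$ is good.
\end{Lemma}

\begin{proof}
By (\ref{Rouquier}), both blocks are Morita equivalent to $Z_1\wr\Sym_w$. In
(\ref{Rouquier})(ii) we conjugate the components of even index. Since
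$[\eta_{i+1}]=[\xi_i]$, it follows from (\ref{wreath class}) that $[\chi_\lambda]$
and $[\psi_{\lambda^+}]$ have the same image in $K_0(Z_1\wr\Sym_w)$.
\end{proof}

Let $\tau^\circ$ be the core obtained from $\tau$ by interchanging the runner of
$y_*$ with the runner on its left. If $y$ is the first gap on the latter runner,
then this replaces $y_*$ with $y_*-1$ and $y$ with $y+1$. Thus $y_0-y_*$ increases,
$\tau^\circ$ is separated, and $\kappa$ is unchanged.

\begin{Lemma}\label{rotate}
The core $\tau$ is good if and only if $\tau^\circ$ is good.
\end{Lemma}

\begin{proof}
The two runners differ by $(y+1-y_*)/p$ beads, and this integer is at least $w$. By
Scopes' theorem~\cite{Sc}, there is a Morita equivalence between $b(\tau,w)$ and
$b(\tau^\circ,w)$ which acts on characters by interchanging the two runners. This
carries $\lambda^+$, formed with respect to $\tau$, to $\lambda^+$, formed with
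respect to $\tau^\circ$.
\end{proof}

\begin{Lemma}\label{reflect}
Suppose that $y_0-y_*>(w+1)p$, that $s_i\kappa\ne\kappa$, and that
$\phi(i)=\phi(i-1)+1$. Then $s_{\phi(i)}\tau$ is separated, with associated
$e$--core $s_i\kappa$. Moreover, it is good if and only if $\tau$ is good.
\end{Lemma}

\begin{proof}
The runners of $\phi(i-1)$ and $\phi(i)$ are adjacent, and neither contains $y_*$.
Interchanging them moves each first gap by at most one and does not change $\phi$.
This gives the first assertion. It also shows that adding or removing an $i$--node
of $\lambda$ corresponds to adding or removing a $\phi(i)$--node of $\lambda^+$.

Let $\Sigma$ be as in section~3 and take $\lambda\in\Sigma$. Every gap of
$\lambda^+$ which is not on the runner of $y_*$ is at least $y_0-wp-1>y_*$. As
$y_*,y_*+p,\dots$ are all gaps, $\lambda^+$ is $p$--regular. Consequently, the
classes $[\psi_{\lambda^+}]$, for $\lambda\in\Sigma$, are linearly independent.

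The symmetric group blocks in the $\phi(i)$--string through $b(\tau,w)$ therefore
form a realization of $\Sigma$, with $[\lambda]=[\psi_{\lambda^+}]$. By
(\ref{blocks}), we can apply Proposition~\ref{transport} to this realization and
the one given by the general linear groups, starting from either $\kappa$ or
$s_i\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{runner}]
Choose a sequence of involutions $s_i$ leading from $\kappa$ to $\rho$, each of
which changes the core. Repeating the operation $\tau\mapsto\tau^\circ$ makes
$y_0-y_*$ as large as we wish. It also moves the runner of $y_*$ cyclically through
all $e$ places between the other runners. Hence, before applying each $s_i$, we can
arrange that the hypotheses of Lemma~\ref{reflect} hold.

At the end of the sequence we have a separated core with associated $e$--core
$\rho$. Apply $\tau\mapsto\tau^\circ$ until the runner of $y_*$ is immediately to
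the left of the runner of $y_0$. The result is a Rouquier $p$--core for $w$, which
is good by Lemma~\ref{base}. By Lemmas~\ref{rotate} and~\ref{reflect}, the core that
we started with is also good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{iff}]
The conditions are sufficient by Theorem~\ref{runner}. Conversely, suppose that
$B(\kappa,w)$ is Morita equivalent to $b(\tau,u)$, with no assumption on $m$ or
$w$. Note that $p$ is odd because $e\ge2$. The defect groups of $b(\tau,u)$ are the
Sylow $p$--subgroups of $C_p\wr\Sym_u$.

The $p$--rank of a defect group is the largest complexity of a module in the
block~\cite{AE}, so $u=w$ by (\ref{blocks}). The order of a defect group is the
largest elementary divisor of the Cartan matrix, so $a=1$.

Let $\pi(x)=\prod_{i\ge1}(1-x^i)^{-1}$. The numbers of simple modules in the two
blocks are the coefficients of $x^w$ in $\pi(x)^e$ and in $\pi(x)^{p-1}$. Hence
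$e=p-1$, and $q$ is a primitive root modulo $p^2$.

For these values of $a$ and $e$, by~\cite{Ol}, the numbers of ordinary characters
in the two blocks are the coefficients of $x^w$ in
$$\pi(x)^p\prod_{i\ge1}\pi(x^{p^i})\qquad\text{and}\qquad\pi(x)^p.$$
These numbers are the dimensions of the centres, so they agree. This forces $w<p$.
\end{proof}

\section{The graded $q$--Schur algebra}

We now allow $m$ to be arbitrary and assume that $w<p$.

The {\sf Fock space} $\F$ is the free $\Z[v,v^{-1}]$--module with basis
$\{\ket\lambda\}$ indexed by all partitions. We have
$d_{\lambda\mu}(v)\in\delta_{\lambda\mu}+v\N[v]$, and $d_{\lambda\mu}(v)\ne0$ only
if $\mu$ dominates $\lambda$. Define a second basis $\{b_\mu\}$ of $\F$ by
$$\ket\lambda=\sum_\mu d_{\lambda\mu}(v)\,b_\mu.$$
We label the Weyl modules and simple modules of the $q$--Schur algebra by the
conjugates of their highest weights. With this convention, let $S(\kappa,w)$ be the
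basic algebra of the block corresponding to $\Par(\kappa,w)$.

\begin{Point}{\cite{SW,We,VV}; see also~\cite{Ar}.}\label{Schur}
Over $k$, and over $\mathbb C$ at a primitive $e$th root of unity, the algebras
$S(\kappa,w)$ are graded and quasi--hereditary, and the following hold.
\begin{enumerate}
\item[\rm(i)] The sum of their graded Grothendieck groups is $\F$, and the Weyl
modules have classes $\ket\lambda$. The Cartan tensor of $S(\kappa,w)$ is
$$\mathfrak s(\kappa,w)=\sum_{\lambda\in\Par(\kappa,w)}\ket\lambda\otimes\ket\lambda.$$
\item[\rm(ii)] For each residue $i$ their module categories form a graded
$\mathfrak{sl}_2$--categorification. The functors act on $\F$ as the Chevalley
generators $E_i$ and $F_i$ of $U_v(\widehat{\mathfrak{sl}}_e)$.
\item[\rm(iii)] Over $\mathbb C$ the simple modules have classes $b_\mu$. Over $k$
each $b_\mu$ is an $\N[v,v^{-1}]$--linear combination of the classes of the simple
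modules.
\end{enumerate}
\end{Point}

By (iii), if the decomposition numbers of a block over $k$ are the integers
$d_{\lambda\mu}(1)$, then its graded simple modules have classes $b_\mu$.

We need two further properties of the basis $\{b_\mu\}$. The first is a
$v$--analogue of Steinberg's tensor product theorem. In~\cite{LT} it is stated for
the basis $G^-$, which becomes our basis after conjugating partitions and
inverting~$v$.

\begin{Point}{(Leclerc--Thibon \cite[Theorem~6.9 and \S7]{LT})}\label{Heisenberg}
The ring $\Lambda$ of symmetric functions acts on $\F$ by
$$s_\gamma\,b_{\mu[\alpha]}=\sum_\sigma c^\sigma_{\alpha\gamma}\,b_{\mu[\sigma]},$$
and this action commutes with all of the $E_i$ and $F_i$.
\end{Point}

\begin{Point}{(Leclerc--Miyachi~\cite{LM}; see also~\cite{CT:filt})}\label{closed}
Suppose that $u\le w$. For $\mu\in\Par(\rho,u)$, identify $b_\mu$ with
$\prod_is_{\mu^{\dagger(i)}}[X_i]$, and put $X_e=0$. Then
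$$\ket\lambda=\prod_{i=0}^{e-1}s_{\lambda^{\dagger(i)}}[X_i+vX_{i+1}]
  \qquad\text{for all }\lambda\in\Par(\rho,u).$$
\end{Point}

From now on we multiply all degrees in $S(\kappa,w)$ by $m$, so that $v=t^m$.

Let $\bar B(\kappa,w)$ be the reduction modulo $p$ of the image of $\OO\GL_n(q)$ in
the sum of the representations $\chi_\lambda$, for $\lambda\in\Par(\kappa,w)$. This
is a quotient of $B(\kappa,w)$ with the same simple modules.

\begin{Point}{\cite{DJ,Ta,CPS}}\label{Takeuchi}
The algebra $\bar B(\kappa,w)$ is Morita equivalent to $S(\kappa,w)$, by an
equivalence which sends $[\chi_\lambda]$ to the class of the Weyl module labelled
by $\lambda$.
\end{Point}

The $\bar B(\kappa,w)$--modules are exactly the $B(\kappa,w)$--modules which are
quotients of lattices having only unipotent constituents. This property is
preserved by Harish--Chandra induction and restriction, and by taking summands. So
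the algebras $\bar B$ give realizations in the sense of section~3, and their
complexes $\Theta$ are the restrictions of those for the algebras $B$.

Let $R=Z_m\wr\Sym_w$ and $\bar R=\bar Z\wr\Sym_w$. These are graded algebras, with
$\Sym_w$ in degree zero. Using (\ref{Rouquier})(i), we identify
$B(\rho,w)$--modules with $R$--modules.

\begin{Lemma}\label{graded base}
\begin{enumerate}
\item[\rm(i)] The simple module $D(\mu)$ of $B(\rho,w)$ corresponds to the
$R$--module $D(\mu^\dagger)$, and $[\chi_\lambda:D(\mu)]=d_{\lambda\mu}(1)$ for
$\lambda,\mu\in\Par(\rho,w)$.
\item[\rm(ii)] The $\bar B(\rho,w)$--modules correspond to the $\bar R$--modules.
\item[\rm(iii)] There is a graded Morita equivalence $\Gamma$ from $\bar R$ to
$S(\rho,w)$ which sends $[D(\mu^\dagger)]$ to $b_\mu$. After forgetting the
gradings, $\Gamma$ is adapted.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) By (\ref{wreath class}) and (\ref{closed}), the multiplicity of
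$D(\mu^\dagger)$ in $\xi(\lambda^\dagger)$ is $d_{\lambda\mu}(1)$. This matrix is
unitriangular, so there is only one way to match its rows and columns along
non--zero entries. The claim now follows from (\ref{blocks}).

(ii) First let $w=1$. In the basic order of $B(\emptyset,1)$, the kernel of the
action on the unipotent representations is a pure ideal of rank $m$. It is
supported at the vertex $0$, because the exceptional characters reduce to $D_0$.
Its reduction is thus an ideal of dimension $m$ in $k[z]/(z^{m+1})$, and so equals
$(z)$. In general, by (\ref{Rouquier})(i), the unipotent characters correspond to
the characters of the wreath product which involve no exceptional character. The
corresponding quotient order is the wreath product of the quotient order for $w=1$.
Its reduction is $\bar R$.

(iii) By (ii) and (\ref{Takeuchi}), there is an adapted Morita equivalence from
$\bar R$ to $S=S(\rho,w)$. So $S$ carries a second grading, as the basic algebra of
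$\bar R$. The second grading is positive and is generated in degrees $0$ and $m$.

The Cartan tensor of $\bar Z$ is
$$W=\sum_{i=0}^{e-1}(X_i+vX_{i+1})(Y_i+vY_{i+1}).$$
By (\ref{wreath Cartan}), the Cartan tensor of $\bar R$ is $h_w[W]$. The Cauchy
identity and (\ref{closed}) give
\begin{equation}\label{Cauchy}
h_u[W]=\mathfrak s(\rho,u)\qquad\text{for all }u\le w.
\end{equation}
By (i) and (\ref{Schur}), the two gradings on $S$ therefore have the same graded
Cartan matrix. In particular, both are positive, with all degrees divisible by $m$.

For the second grading $\rad^lS=S_{\ge lm}$ for all $l$. For the first grading
$\rad^lS\subseteq S_{\ge lm}$, and equality follows by comparing dimensions.
Consequently, both graded algebras are isomorphic to
$\bigoplus_l\rad^lS/\rad^{l+1}S$, by isomorphisms which induce the identity on
$S/\rad S$. Composing these isomorphisms gives $\Gamma$. Since the simple modules
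are fixed, $\Gamma$ is still adapted.
\end{proof}

Fix a sequence of involutions $s_i$ leading from $\rho$ to $\kappa$, each of which
changes the core. Composing the corresponding equivalences (\ref{Rickard}) gives
\begin{align*}
\Theta_B&\colon D^b(R)\longrightarrow D^b(B(\kappa,w)),\\
\Theta_{\bar B}&\colon D^b(\bar R)\longrightarrow D^b(\bar B(\kappa,w)),\\
\Theta_S&\colon D^b(S(\rho,u))\longrightarrow D^b(S(\kappa,u)),\qquad u\ge0.
\end{align*}
By (\ref{Schur})(ii), the complexes which define $\Theta_S$ are graded. The shifts
on their terms depend only on the cores in the sequence, and not on $u$ or on the
field. Hence $\Theta_S$ acts on the graded Grothendieck groups by a single operator
$\Phi$, which is a $\Z[v,v^{-1}]$--linear combination of products of divided powers
of the $E_i$ and $F_i$.

Write $\Phi(b_\sigma)=\sum_\mu\Phi_{\mu\sigma}b_\mu$, where $\sigma$ has core $\rho$
and $\mu$ has core $\kappa$. Let $\bar\Phi$ be the operator whose matrix entries
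$\bar\Phi_{\mu\sigma}$ are obtained by replacing $v$ with $v^{-1}$.

\begin{Lemma}\label{linear}
The operators $\Phi$ and $\bar\Phi$ commute with $\Lambda$, and
$$(\Phi\otimes\bar\Phi)\,\mathfrak s(\rho,u)=\mathfrak s(\kappa,u)
  \qquad\text{for all }u\ge0.$$
\end{Lemma}

\begin{proof}
By (\ref{Heisenberg}), $\Phi$ commutes with $\Lambda$. So does $\bar\Phi$, because
$\Lambda$ acts on the basis $\{b_\mu\}$ by integer matrices.

For the second claim we work over $\mathbb C$. Let $U_\mu$ be the preimage under
$\Theta_S$ of the graded projective module $P_\mu$. The graded Euler characteristic
of the derived homomorphisms from $U_\mu$ to the simple module labelled by $\sigma$
is $\Phi_{\mu\sigma}$. As the Euler form is antilinear in its first variable,
\begin{equation}\label{class}
[U_\mu]=\sum_\sigma\bar\Phi_{\mu\sigma}[P_\sigma].
\end{equation}
There are no homomorphisms from $U_\mu$ to $U_\nu[l]$ for $l\ne0$. Hence
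\begin{equation}\label{Euler}
\dim_t\Hom(U_\mu,U_\nu)
 =\sum_{\sigma,\pi}\Phi_{\mu\sigma}\bar\Phi_{\nu\pi}\dim_t\Hom(P_\sigma,P_\pi).
\end{equation}
By (\ref{Schur})(i), this is the required identity.
\end{proof}

To grade $B(\kappa,w)$ we use the following result.

\begin{Point}{(Rouquier~\cite{Ro})}\label{gradable}
Over a finite dimensional graded $k$--algebra, every direct summand of a tilting
complex is homotopy equivalent to a bounded complex of finitely generated graded
projective modules with homogeneous differential of degree zero.
\end{Point}

Let $T_\mu$ be the preimage under $\Theta_B$ of the projective cover of $D(\mu)$.
Then $T=\bigoplus_\mu T_\mu$ is a tilting complex for $R$, and $\End(T)$ is the basic
algebra of $B(\kappa,w)$. The next result is the main step in the proof of
Theorem~\ref{graded}.

\begin{Proposition}\label{graded class}
Under the hypotheses of Theorem~\ref{graded}, the complexes $T_\mu$ can be graded so
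that
$$[T_\mu]=\sum_{\sigma\in\Par(\rho,w)}\bar\Phi_{\mu\sigma}\,[P(\sigma^\dagger)]$$
in the Grothendieck group of graded projective $R$--modules.
\end{Proposition}

\begin{proof}
The functors $\Theta_B$ and $\Theta_{\bar B}$ commute with inflation. Taking left
adjoints, we see that $\bar T_\mu=T_\mu\otimes_R\bar R$ is the preimage under
$\Theta_{\bar B}$ of the projective $\bar B(\kappa,w)$--module with head $D(\mu)$. In
particular, $\bar T_\mu$ is indecomposable.

Apply Proposition~\ref{transport} at each step of our sequence, beginning with the
equivalence $\Gamma$ of Lemma~\ref{graded base}(iii). It shows that
$\Theta_S\Gamma\Theta_{\bar B}^{-1}$ restricts to an adapted Morita equivalence from
$\bar B(\kappa,w)$ to $S(\kappa,w)$. Both decomposition matrices are unitriangular,
so this equivalence preserves the labels of the simple modules, and hence those of
the projective modules. Therefore, as ungraded complexes,
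$$\Gamma(\bar T_\mu)\cong U_\mu=\Theta_S^{-1}(P_\mu),$$
where $U_\mu$ is now defined over $k$.

Grade $T_\mu$ using (\ref{gradable}). Then $\Gamma(\bar T_\mu)$ and $U_\mu$ are two
graded lifts of one indecomposable complex. Its endomorphism ring is local, so some
homogeneous component of an isomorphism between them is itself an isomorphism. After
shifting the grading on $T_\mu$, we may thus assume that
$\Gamma(\bar T_\mu)\cong U_\mu$ as graded complexes.

The graded simple modules of $S(\rho,w)$ have classes $b_\sigma$, by
Lemma~\ref{graded base}. Those of $S(\kappa,w)$ have classes $b_\mu$, by hypothesis
and (\ref{Takeuchi}). So (\ref{class}) holds over $k$; nothing is needed here about
the blocks in between. Finally, $-\otimes_R\bar R$ induces a bijection on the graded
indecomposable projective modules, so the class of $T_\mu$ has the same coefficients
as the class of $\bar T_\mu$.
\end{proof}

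\begin{proof}[Proof of Theorem~\ref{graded}]
Let $J=t^2+t^4+\dots+t^{2m}$. The ideal $(z)$ of $Z_m$ has basis $z,\dots,z^m$, so
the Cartan tensor of $Z_m$ is $W+JX_0Y_0$. By (\ref{wreath Cartan}) and
(\ref{Cauchy}), the Cartan tensor of $R$ is
$$h_w[W+JX_0Y_0]=\sum_{l=0}^wh_l[JX_0Y_0]\;\mathfrak s(\rho,w-l).$$
Here
$$h_l[JX_0Y_0]=\sum_{\gamma,\delta\vdash l}
   (s_\gamma*s_\delta)[J]\;s_\gamma[X_0]\,s_\delta[Y_0].$$
By Lemma~\ref{Frobenius part}, multiplication by $s_\gamma[X_0]$ is the action of
$s_{\gamma'}\in\Lambda$ from (\ref{Heisenberg}). Since
$s_{\gamma'}*s_{\delta'}=s_\gamma*s_\delta$, the Cartan tensor of $R$ is therefore
$\sum_l\Omega_l\,\mathfrak s(\rho,w-l)$, where
$$\Omega_l=\sum_{\gamma,\delta\vdash l}(s_\gamma*s_\delta)[J]\;
   s_\gamma\otimes s_\delta\ \in\ \Z[t]\otimes\Lambda\otimes\Lambda.$$

Grade $\End(T)$ by means of Proposition~\ref{graded class}. As in (\ref{Euler}), its
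Cartan tensor is obtained from that of $R$ by applying $\Phi\otimes\bar\Phi$. By
Lemma~\ref{linear} the result is
$$\sum_{l=0}^w\Omega_l\,\mathfrak s(\kappa,w-l).$$
By (\ref{Heisenberg}), the coefficient of $b_\mu\otimes b_\nu$ in this tensor is the
polynomial $c_{\mu\nu}(t)$ in the statement of the Theorem.

The term with $l=0$ contributes an element of $\delta_{\mu\nu}+t^m\N[t]$, and each
term with $l>0$ contributes an element of $t^2\N[t]$. So $\End(T)$ has no elements
of negative degree, and its component of degree zero is spanned by the identity maps
of the $T_\mu$. The grading on the basic algebra is thus positive. The block itself
is the endomorphism ring of a sum of unshifted graded projective modules for the
basic algebra, so it inherits a positive grading with the same Cartan invariants.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{all blocks}]
For each $e$ with $2\le e\le n$, the decomposition numbers of the $q$--Schur
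algebras of degree at most $n$ agree with those in characteristic zero for all but
finitely many $p$; see~\cite{Ge}. Choose $p_0$ to be larger than $n$ and all of
these primes.

By~\cite{BR}, every block of $k\GL_n(q)$ is Morita equivalent to a tensor product of
unipotent blocks of groups $\GL_{n'}(q^d)$ with $n'\le n$. Positive gradings pass to
tensor products and to Morita equivalent algebras, so it suffices to consider one
factor. If the order of $q^d$ modulo $p$ exceeds $n$, then the factor is a matrix
algebra. If the order lies between $2$ and $n$, then Theorem~\ref{graded} applies.
If $q^d\equiv1\pmod p$ then, by Puig~\cite{Pu}, the factor is Morita equivalent to
$k[z]/(z^{p^b})\wr\Sym_{n'}$, where $p^b$ is the $p$--part of $q^d-1$. This algebra
is positively graded because $n'<p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Loewy}]
The algebra $R$ has a symmetrizing form supported in degree $2mw$. So its graded
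Cartan invariants satisfy $c_{\sigma\pi}(t)=t^{2mw}c_{\pi\sigma}(t^{-1})$. This
symmetry is preserved by $\Phi\otimes\bar\Phi$. Since the grading on $B(\kappa,w)$
is positive, all of its degrees are therefore at most $2mw$. The proof of
Theorem~\ref{graded} shows that the radical lies in degrees at least $\min(m,2)$.
Hence $\rad^lB(\kappa,w)=0$ whenever $l>2mw/\min(m,2)=w\max(m,2)$.
\end{proof}

The bound in Corollary~\ref{Loewy} is attained by $B(\rho,w)$, because $Z_m$ has
Loewy length $\max(m,2)+1$.

\end{document}
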